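# DEFORMATIONS OF ANALYTIC DISCS AND THE LEVI PROBLEM OVER LOG TERMINAL SPACES AND FANO MANIFOLDS

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Levi problem and the union problem are solved affirmatively over Stein spaces with log terminal singularities, which need not be isolated. A domain over a Fano manifold is shown to be holomorphically convex if and only if it satisfies the continuity principle for discs of bounded area, and to be Stein if and only if, in addition, it contains no rational curve. The proof deforms an analytic disc away from the singular set while keeping its centre fixed.

Bibliography: 23 titles.

## 0. Introduction

This paper asks when the continuity principle forces a domain to be holomorphically convex.

A *domain over* a complex space $X$ is a complex space $D$, countable at infinity, with a locally biholomorphic map $\pi\colon D\to X$. It is *locally Stein* if every point of $X$ has a neighbourhood with Stein preimage. The Levi problem asks whether such a domain is Stein. The union problem asks the same about an increasing union of Stein domains.

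A normal space $X$ is called *log terminal* if every point has a neighbourhood $U$ and a holomorphic section $\sigma$ of some $K^{-m}$, $m\ge1$, over $U_{\rm reg}$ such that the volume form $|\sigma|^{-2/m}$ has finite mass. Equivalently, $X$ locally carries an effective $\mathbb Q$-divisor making it a Kawamata log terminal (klt) pair. Quotient, toric and canonical singularities are of this kind.

A projective manifold $X$ is of *Fano type* if there is a klt pair $(X,\Gamma)$ with $-(K_X+\Gamma)$ ample. Fano manifolds and projective toric manifolds are examples.

Let $\Delta$ be the unit disc. Areas in $D$ are measured by a Hermitian metric on $X$. The following notion is that of Ivashkovich and Shevchishin ([1], Definition 4.1), restricted to discs.

**Definition.** A domain $D$ is *disc-convex* if, for every sequence of holomorphic discs $\varphi_j\colon\overline\Delta\to D$ of bounded area that converges in $D$ near $\partial\Delta$, the images $\varphi_j(\overline\Delta)$ lie in one compact subset of $D$.

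**Main theorem.** *Let $D$ be a domain over $X$.*

1. *Let $X$ be a log terminal Stein space. If $D$ is locally Stein, or disc-convex, or an increasing union of Stein open subsets, then $D$ is Stein.*
2. *Let $X$ be a manifold of Fano type. Then $D$ is holomorphically convex if and only if it is disc-convex. It is Stein if and only if, in addition, it contains no rational curve.*

**Corollary 1.** *Every locally pseudoconvex domain with Lipschitz boundary in a manifold of Fano type is holomorphically convex.*

**Corollary 2.** *Let $D$ be a disc-convex domain over an $n$-dimensional manifold of Fano type with Kähler form $\omega$. If $D$ contains a compact $\pi^*\omega$-symplectic submanifold of real dimension greater than $n$, then $D$ contains a rational curve.*

Corollary 2 is a higher-dimensional companion of the main result of [1], which finds rational curves in envelopes of meromorphy of symplectic spheres in surfaces.

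For smooth $X$, part 1 is due to Oka [2] and Docquier and Grauert [3]. The Levi problem for isolated singularities was solved by Andreotti and Narasimhan [4] and, for many-sheeted domains, by Colţoiu and Diederich [5]. For non-isolated singularities Fornæss and Narasimhan [6] obtained partial results. The survey [7] discusses both problems; see also [8]. We do not treat arbitrary normal singularities.

Over compact manifolds the classical solutions use symmetry. They cover projective space [9], [10], homogeneous manifolds [11] and generalized Hirzebruch manifolds [12]. Part 2 requires no automorphisms. When the canonical bundle is negative, Takayama [13] proved holomorphic convexity assuming a plurisubharmonic exhaustion. Ohsawa [14] mapped smoothly bounded pseudoconvex domains properly to open subsets of $\mathbb C^N$. Our main task is to construct the exhaustion.

In part 2, disc-convexity cannot be weakened to local Steinness: consider a punctured ball in the blow-up of $\mathbb P^2$ at its centre. Nor can the condition on $X$ be dropped, as Grauert's pseudoconvex domains in tori show.

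We maximize a functional on a space of discs and test its second variation on a holomorphic frame that is unitary along the boundary. This use of the frame comes from the analytic construction of rational curves by Du, Guo and Xie [15]; compare also [16], [17]. The new step is Proposition 2.3. It moves a second interior point of the disc to a definite distance from the singular set, however close the centre is to that set.

## §1. Two plurisubharmonic functions

In §§1 and 2, $Y\subset\mathbb C^N$ is a closed log terminal analytic set of pure dimension $\nu$, and $\Sigma\supset\operatorname{Sing}Y$ is a nowhere dense analytic subset. Put $Y^\circ=Y\setminus\Sigma$, and let $B$ be the unit ball. Let $(Z,p)$ be a locally Stein domain over $Y^\circ$ with $p(Z)\subset B$. No condition is imposed over $\Sigma$.

We give $Z$ the induced Euclidean metric and regard functions on $Y$ as functions on $Z$. We write $\mathcal L$ for the Levi form and psh for plurisubharmonic.

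By Cartan's Theorem A we can fix the following data.

(a) Entire functions $h=(h_1,\dots,h_k)$ vanishing on $\Sigma$, with no other common zeros in $2\overline B$, and with $|h|\le1$ on $\overline B$.

(b) Entire vector fields $\xi_1,\dots,\xi_l$ that are tangent to $Y$, vanish on $\Sigma$, and span $TY^\circ$ over $2\overline B$. After scaling, the flow $s(y,t)=\exp(\sum t_i\xi_i)(y)$ is holomorphic near $\overline B\times\{|t|\le1\}$. It preserves $Y^\circ$.

(c) Sections $\sigma_1,\dots,\sigma_q$ generating the reflexive sheaf $\mathcal O(-mK_Y)$ over $2\overline B$, where $m$ is sufficiently divisible.

Suitable powers of the local sections in the definition of log terminality are combinations of the $\sigma_i$. Hence the volume form
$$\mu=\Big(\sum|\sigma_i|^2\Big)^{-1/m}$$
is smooth and has finite mass on $Y^\circ\cap2B$.

For a basis $v=(v_1,\dots,v_\nu)$ of a tangent space, write $\sigma_i=c_i(v_1\wedge\dots\wedge v_\nu)^m$ and put $|v|_\mu=(\sum|c_i|^2)^{-1/(2m)}$. Then
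$$\log|v|_\mu\ \text{ is superharmonic for every holomorphic frame }v\text{ along a disc.}\tag{1.1}$$

**Lemma 1.1.** *There is a psh function $u\ge0$ on $Z$ such that all the sets $\{u\le c,\ |h|\ge1/c\}$ are relatively compact in $Z$.*

**Proof.** As in [3] and [11], we measure the distance to the boundary along flows. Let $d(z)$ be the largest $r\le1$ such that $t\mapsto s(p(z),t)$, $|t|<r$, lifts to $Z$ with $0\mapsto z$. Put $\rho=-\log d\ge0$.

For a coordinate ball $U\subset Z$, the pull-back of $Z$ under $s$ is locally Stein over $U\times\{|t|<1\}$, hence Stein by Oka's theorem. The function $d$ is its boundary distance in the $t$-directions along the section $t=0$. Therefore $\rho$ is psh.

Fix a compact set $K\subset Z$ and $0<\varepsilon\le1/4$ with $\varepsilon\rho\le1$ on $K$. Put
$$Z'=\{\rho<3/\varepsilon,\ \log|h|>-3/\varepsilon\}.$$
The maps $s(y,\cdot)$ are submersions at $0$, uniformly for $y\in p(Z')\Subset Y^\circ$. So there is $r>0$ such that $p$ maps the ball of radius $r$ about any point of $Z'$ isometrically onto a geodesic ball of $Y^\circ$.

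Choose a maximal $r/10$-separated set $\{a_i\}\subset Z'$. The balls $B(a_i,r/5)$ have bounded overlap. On a neighbourhood of $\overline{Z'}$ they admit a subordinate partition of unity $\{\beta_i\}$ with uniformly bounded $C^2$-norms. Form the locally finite graph in which two balls are joined when they meet. Let $n_i\le\infty$ be the graph distance to the finite set of balls meeting $K$. For large $L$, the function
$$\tau=\sum\beta_i\min(1,n_i/L)$$
satisfies $\mathcal L\tau\ge-\varepsilon$. Where defined, it vanishes on $K$ and equals $1$ outside a compact subset of $Z$. Set
$$w=\max\big(\tau+\varepsilon\log|h|+\varepsilon|p|^2-\tfrac12,\ \ \varepsilon\rho-1,\ \ 0\big).$$
Outside $Z'$ the first entry does not affect the maximum, so $w$ extends to a psh function on $Z$. It vanishes on $K$. If $\varepsilon$ is small in terms of $c$, then $w\ge1/4$ on $\{\rho\le c,\ |h|\ge1/c\}$ outside a compact set.

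Take compact sets $K_j$ whose interiors exhaust $Z$, numbers $\varepsilon_j\to0$, and the corresponding functions $w_j$. The locally finite sum $u=\rho+\sum w_j$ has the required property. ∎

The finiteness of $\mu$ is used only in the next lemma.

**Lemma 1.2.** *There is a smooth strictly psh function $\chi\colon Y^\circ\cap B\to[0,1]$ such that*
$$M(y):=\frac{\det\big(\mathcal L\chi(v_a,\bar v_b)\big)}{|v|_\mu^2}\longrightarrow\infty\qquad\text{as }|h(y)|\to0 .$$
*The quotient does not depend on the basis $v$ of $T_yY$.*

**Proof.** We work over a neighbourhood of $Y\cap\overline B$. By Hironaka's theorem, finitely many blow-ups over $\Sigma$ give a manifold $\widetilde Y$ on which the preimage of $\Sigma$ is a simple normal crossing divisor $\sum E_i$ and the $\sigma_i$ generate an invertible sheaf. Let $s_i$ be the canonical section of $\mathcal O(E_i)$, with a smooth metric. Then $\mu$ is comparable to $\prod|s_i|^{2b_i-2}$ times a smooth volume form. Finiteness of mass gives $b_i>0$.

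Some divisor $-\sum a_iE_i$ with $a_i\ge0$ is relatively ample. For suitable metrics and large $C$, the form
$$\widetilde\omega=dd^c\Big(C|y|^2+\sum a_i\log|s_i|^2\Big)\tag{1.2}$$
therefore extends to a Kähler form on $\widetilde Y$. Fix $0<\beta<\min_i(1,b_i)$ and put
$$\psi=C|y|^2+\sum a_i\log|s_i|^2+\kappa\sum|s_i|^{2\beta}.$$
For small $\kappa>0$, in coordinates with $E_i=\{z_i=0\}$, we have
$$dd^c\psi\ge c\Big(\widetilde\omega+\sum|z_i|^{2\beta-2}\sqrt{-1}\,dz_i\wedge d\bar z_i\Big).$$
The function $\chi=e^{\varepsilon\psi}$ is bounded and satisfies $dd^c\chi\ge\varepsilon e^{\varepsilon\psi}dd^c\psi$. Hence
$$M\ge c'\prod|s_i|^{2(\nu\varepsilon a_i+\beta-b_i)}.$$
All the exponents are negative for small $\varepsilon$. It remains to divide $\chi$ by its supremum. ∎

## §2. Deformations of discs and the second variation

Let $\mathcal H$ be the Banach algebra of holomorphic functions on $\Delta$ with derivative in the Hardy space $H^2$. Its spectrum is $\overline\Delta$, and its bounded sets are precompact in $C(\overline\Delta)$.

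In this section a *disc* is a continuous map $F\colon\overline\Delta\to Z$ with $f=p\circ F\in\mathcal H^N$. We write $\langle\cdot\rangle$ for the mean over $\partial\Delta$, $\|\cdot\|$ for the corresponding $L^2$-norm, and $\mathcal P$ for the Poisson extension.

**Lemma 2.1.** *Let $F$ be a disc.*

*(i) There is an $N\times\nu$ matrix $V$ over $\mathcal H$ whose columns form a basis of $T_{f(\zeta)}Y$ for all $\zeta\in\overline\Delta$, and an orthonormal basis for $|\zeta|=1$.*

*(ii) If $w\in\mathcal H^N$ is tangent to $Y$ along $f$, there is a holomorphic family of discs $F_t$ with $F_0=F$, $F_t(0)=F(0)$ and $\partial_tf_t|_{t=0}=\zeta w$.*

**Proof.** The matrix $\Xi=(\xi_i\circ f)$ has rank $\nu$ everywhere on $\overline\Delta$. Its $\nu\times\nu$ minors therefore generate the unit ideal of $\mathcal H$. Cramer's rule gives a matrix $A$ over $\mathcal H$ with $\Xi A\Xi=\Xi$. Thus $e=\Xi A$ is an idempotent with image $f^*TY$. For small $t$, the maps $f_t=s(f,t\zeta Aw)$ lift to $Z$, which proves (ii).

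The idempotents $e(r\zeta)$, $0\le r\le1$, form a continuous path, so $e$ is conjugate over $\mathcal H$ to a constant matrix. This gives a frame $V_0$ over $\mathcal H$. Every positive definite matrix function of class $W^{1,2}$ on the circle factors as $\Phi^*\Phi$ with $\Phi$ invertible over $\mathcal H$ (spectral factorization; see [18]). Factor $V_0^*V_0$ in this way and take $V=V_0\Phi^{-1}$. ∎

Let $\Pi(z)$ be the orthogonal projection of $\mathbb C^N$ onto $T_{p(z)}Y$. Put $\lambda(z)=\log|v|_\mu$, where $v$ is an orthonormal basis of this space. Fix a smooth function $G>0$ on $Z$ such that $g=-\log G$ is an exhaustion and
$$|dG|\le1,\qquad|\mathcal LG|\le1,\qquad g\ge\max(u,-\lambda),\qquad e^g\ge|d\Pi|+|d\lambda|.\tag{2.1}$$
A locally finite sum of bump functions with sufficiently small positive coefficients will do. Note that $g\ge0$. Define the *energy* of a disc by
$$E(F)=\big\langle e^{2g\circ F}|f'|^2\big\rangle .$$
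By (2.1), the angular derivatives of $g\circ F$, $\lambda\circ F$ and $\Pi\circ F$ on $\partial\Delta$ have $L^2$-norm at most $E(F)^{1/2}$. So does the radial derivative of $\lambda\circ F$.

**Lemma 2.2.** *Every disc $F$ lies in $\nu$ holomorphic families $F_t$ with fixed centre whose velocities $v_1,\dots,v_\nu$ have the following properties.*

*(i) For each family, $|v_a|\le1$ on $\partial\Delta$, and at $t=0$*
$$\partial_t\partial_{\bar t}\langle g\circ F_t\rangle\le2,\qquad\partial_t\partial_{\bar t}E(F_t)\le C\,(1+E(F)),$$
*where $C$ does not depend on $F$.*

*(ii) $\log|v(1/2)|_\mu\ge-\nu\log2-3(\nu+1)\langle g\circ F\rangle$.*

**Proof.** We first estimate the derivative of the frame $V$ of Lemma 2.1. On the circle $\Pi V=V$, so
$$(1-\Pi)\,\partial_\theta V=(\partial_\theta\Pi)V .$$
This bounds the normal part of $V'$.

The tangential part is described by $S=\zeta V^*V'$. This matrix is Hermitian, because $V^*V=1$ on the circle. It is nonnegative, because $V^*V\le1$ in $\Delta$ by the maximum principle. Thus $|S|\le\operatorname{tr}S$. By (1.1),
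$$\tfrac12\log\det V^*V=\log|V|_\mu-\lambda\circ F\ \ge\ \mathcal P[\lambda\circ F]-\lambda\circ F,\tag{2.2}$$
with equality on the circle. Comparing radial derivatives gives, almost everywhere on $\partial\Delta$,
$$0\le\operatorname{tr}S\le\partial_r\mathcal P[\lambda\circ F]-\partial_r(\lambda\circ F).$$
The radial and angular derivatives of a harmonic function have the same $L^2$-norm. Consequently $\|V'\|\le3E(F)^{1/2}$.

Let $O$ be the outer function with $|O|=G\circ F$ on the circle. Then $\log O\in\mathcal H$ and $\|O'/O\|\le2E(F)^{1/2}$. Put $v_a=\zeta OV_a$, where $V_a$ is the $a$-th column of $V$, and use Lemma 2.1(ii). On the circle,
$$|v_a|=G,\qquad\|G^{-1}v_a'\|\le1+5E(F)^{1/2}.$$
By (2.1), $\mathcal Lg(v_a)\le2$. The weight $W=G^{-2}$ satisfies $|\partial W(v_a)|\le2W$ and $|\mathcal LW(v_a)|\le8W$. Hence
$$\partial_t\partial_{\bar t}\big(W(F_t)|f_t'|^2\big)\le8W|f'|^2+4W|f'||v_a'|+W|v_a'|^2 .$$
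Integration proves (i).

By (2.2),
$$\log|v(1/2)|_\mu\ge-\nu\log2+\mathcal P[(\lambda-\nu g)\circ F](1/2).$$
Since $\lambda\ge-g$ and the Poisson kernel at $1/2$ is at most $3$, this proves (ii). ∎

**Proposition 2.3.** *For every $c>0$ there is $\varepsilon(c)>0$ with the following property. If $z\in Z$ is the centre of a disc $F_0$ with $\langle g\circ F_0\rangle\le c$, then $z$ is the centre of a disc $F$ with*
$$\langle g\circ F\rangle\le c+3,\qquad|h(F(1/2))|\ge\varepsilon(c).$$

**Proof.** Choose $0<\eta\le1$ with $\eta E(F_0)\le1$. On the set of discs with centre $z$ consider
$$J(F)=\chi(F(1/2))-\langle g\circ F\rangle-\eta E(F).$$
Its supremum $J_*$ lies in $[-c-1,1]$. Let $\mathcal B$ be the set of discs with $J\ge J_*-1$. On $\mathcal B$,
$$\langle g\circ F\rangle+\eta E(F)\le c+3.\tag{2.3}$$

*Step 1. Compactness.* By (2.3), the maps $f=p\circ F$, $F\in\mathcal B$, form a bounded set in $\mathcal H^N$. The functions $g\circ F$ on the circle have bounded means and bounded derivatives in $L^2$, so they are uniformly bounded. Thus all the boundary loops lie in one compact subset of $Z$. Since $u\le g$, the maximum principle bounds $u\circ F$ uniformly on $\overline\Delta$.

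Suppose that $F_j\in\mathcal B$, that $f_j\to f$ uniformly, and that $f$ avoids $\Sigma$. By Lemma 1.1 the images of the $F_j$ lie in a compact subset of $Z$. A subsequence then converges to a disc $F$. The energy is weakly lower semicontinuous, so $J(F)\ge\limsup J(F_j)$ along this subsequence.

*Step 2. A barrier against $\Sigma$.* Take a maximizing sequence $F_j$ with $f_j\to f_*$ uniformly. The limit may meet $\Sigma$ at interior points. We prevent this by adding a pluriharmonic term to $J$.

The loop $h\circ f_*|_{\partial\Delta}$ has finite length and avoids $0$. So a generic linear combination $a$ of the $h_i$ has no zeros on $f_*(\partial\Delta)$. Fix $r>0$ such that $a\circ f$ has no zeros in a fixed collar of $\partial\Delta$ whenever $\sup|f-f_*|\le r$. We may assume that all $f_j$ satisfy this inequality.

Each $a\circ f_j$ has finitely many zeros, and $h\circ f_j$ vanishes nowhere. Hence there is a linear combination $b$ of the $h_i$, with $|b|\le1$ on $\overline B$, such that $a\circ f_j$ and $b\circ f_j$ have no common zeros for any $j$. Define
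$$R(f)=\prod_{a(f(\zeta))=0}b(f(\zeta)),$$
counting zeros with multiplicity. By the residue formula, $R$ is holomorphic in $f$ for the uniform norm. We have $R(f_j)\ne0$, while $R(f)=0$ whenever $f$ meets $\Sigma$. Also $|R|\le1$ on discs in $\overline B$.

On the discs with centre $z$ and $\sup|f-f_*|\le r$, consider
$$J_\delta(F)=J(F)-\langle|f-f_*|^2\rangle+\delta\log|R(f)|\ \le\ J(F).$$
Testing on the $F_j$ shows that $\sup J_\delta\to J_*$ as $\delta\searrow0$. For small $\delta$, a maximizing sequence for $J_\delta$ eventually lies in $\mathcal B$, and $|R|$ is bounded below along it. Its uniform limits therefore avoid $\Sigma$. By Step 1, $J_\delta$ has a maximizer $F_\delta\in\mathcal B$.

Moreover,
$$\langle|f_\delta-f_*|^2\rangle\le J_*-\sup J_\delta\to0 .$$
By precompactness, $f_\delta\to f_*$ uniformly. Fix $\delta$ so small that $\sup|f_\delta-f_*|<r$, and put $F=F_\delta$.

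*Step 3. The second variation.* Along each family of Lemma 2.2, the function $J_\delta(F_t)$ has a local maximum at $t=0$. The term $\log|R(f_t)|$ is harmonic in $t$. Using (2.3), we obtain
$$\mathcal L\chi(v_a(1/2))\le2+C\eta(1+E(F))+1\le3+C(c+4).$$
Hadamard's inequality and Lemma 2.2(ii) now give
$$M(f(1/2))\le\big(3+C(c+4)\big)^\nu\,4^\nu\,e^{6(\nu+1)(c+3)} .$$
This bound does not depend on $z$, $F_0$, $\eta$ or $\delta$. Lemma 1.2 completes the proof. ∎

**Corollary 2.4.** *Let $z_j\in Z$ be centres of discs on whose boundaries the mean of $g$ is at most $c$. After passing to a subsequence, there are holomorphic maps $F_j\colon2\Delta\to Z$ with $F_j(0)=z_j$ such that $p\circ F_j$ converges locally uniformly on $2\Delta$, and $F_j$ converges in $Z$ locally uniformly on $2\Delta\setminus\{0\}$.*

**Proof.** Take the discs of Proposition 2.3. Their projections are bounded, so we may assume that they converge on $\Delta$ to a map $f$. Since $h(f(1/2))\ne0$, there is $r<1/4$ such that $h\circ f$ has no zeros in $\{0<|\zeta|\le2r\}$.

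On $|\zeta|\le1/2$, the Poisson inequality gives $u\circ F_j\le3(c+3)$. By Lemma 1.1, a subsequence converges in $Z$ on $\{0<|\zeta|<2r\}$. It remains to replace $\zeta$ by $r\zeta$. ∎

## §3. Degenerating discs and plurisubharmonic exhaustions

From now on $X$ is a log terminal Stein space or a manifold of Fano type. Corollary 2.4 reduces the problem to discs that degenerate at a single point. We therefore introduce the following condition.

$(*)$ *The domain $D$ is locally Stein over $X_{\rm reg}$. Furthermore, whenever holomorphic maps $\varphi_j\colon2\Delta\to D_{\rm reg}$ have bounded area on $\Delta$ and converge in $D_{\rm reg}$ locally uniformly on $2\Delta\setminus\{0\}$, the set $\{\varphi_j(0)\}$ is relatively compact in $D$.*

**Lemma 3.1.** *Condition $(*)$ holds in each of the following cases:*

*(a) $D$ is disc-convex;*

*(b) $X$ is Stein and $D$ is locally Stein;*

*(c) $X$ is Stein and $D$ is an increasing union of Stein open subsets $D_k$.*

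**Proof.** (a) Over a coordinate ball, disc-convexity implies the usual continuity principle for continuous families of discs. By Oka's theorem, $D$ is locally Stein over $X_{\rm reg}$. The rest of $(*)$ is a special case of the definition.

(b) Since $X$ is Stein, the maps $\pi\circ\varphi_j$ converge also at $0$. For small $r$ and large $j$, the disc $\varphi_j(r\overline\Delta)$ lies in a fixed Stein set $\pi^{-1}(U)$, and its boundary converges there. Apply the maximum principle.

(c) Local Steinness over $X_{\rm reg}$ follows from the Behnke–Stein theorem. Let $\varphi_j$ be as in $(*)$. It suffices to find a subsequence with relatively compact centres.

The sets $\pi\varphi_j(\overline\Delta)$ lie in a compact subset of $X$. Resolve the singularities near this set and lift the discs to the resolution $\widetilde X$. The lifts have bounded area by Stokes' formula, because a Kähler form of the shape (1.2) is exact over $X_{\rm reg}$. By Gromov compactness ([1], Theorem 3.1), a subsequence converges to a stable curve consisting of a disc and trees of spheres.

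By [1], Theorem 3.4, the stable curves close to this limit form a holomorphic family over a Banach analytic set of finite codimension. Such a set is locally connected ([1], Theorem 3.3). Let $\mathcal M$ be a small connected neighbourhood of the limit. It contains the discs of our subsequence for large $j$. The boundary loops of all curves of $\mathcal M$, projected to $X$, lift continuously into a compact neighbourhood $K\subset D$ of $\lim\varphi_j(\partial\Delta)$.

Choose $k$ such that $D_k$ contains $K$ and one of these discs $\varphi_j(\overline\Delta)$. Consider the curves of $\mathcal M$ for which the lift of the boundary extends to a lift of the whole curve to $D_k$. They form a nonempty open subset of $\mathcal M$. This subset is also closed, since all the lifts lie in the compact $\mathcal O(D_k)$-hull of $K$. So it is all of $\mathcal M$, and the centres $\varphi_j(0)$ eventually lie in this hull. ∎

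We use two classical results. The theorem of Poletsky and Rosay [19] says that, for a continuous function $g\ge0$ on a complex manifold,
$$P_g(x)=\inf\{\langle g\circ\varphi\rangle:\ \varphi\text{ holomorphic near }\overline\Delta,\ \varphi(0)=x\}$$
is psh. The theorem of Grauert and Remmert [20] says that psh functions on a normal space extend across analytic subsets of codimension at least two. In particular, they are locally bounded above near such subsets.

**Theorem 3.2.** *If $D$ satisfies $(*)$ and $\pi(D)\Subset X$, then there is a psh function $P\colon D\to[0,\infty)$ all of whose sublevel sets are relatively compact.*

**Proof.** *The Stein case.* After shrinking $X$ around $\overline{\pi(D)}$, embed it as a closed analytic set $Y\subset\mathbb C^N$ with $\pi(D)\subset B$. Take $\Sigma=\operatorname{Sing}Y$ and $Z=D_{\rm reg}$. Let $g$ be as in §2, and let $P$ be the psh extension of $P_g$ to $D$.

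Suppose that $x_j\in D_{\rm reg}$ and $P(x_j)<c$. By Corollary 2.4, a subsequence consists of centres of discs as in $(*)$. So $x_j$ has a limit point in $D$. Since $D_{\rm reg}$ is dense in the open set $\{P<c\}$, this set is relatively compact.

*The Fano type case.* Choose $m$ such that $L=\mathcal O(m(K_X+\Gamma))$ is a line bundle and $L^{-1}$ gives a projectively normal embedding. Let $Y\subset\mathbb C^N$ be the affine cone and put $\Sigma=\{0\}$. Then $Y^\circ$ is $L$ minus its zero section.

Let $\gamma$ be a local equation of $m\Gamma$, and let $w$ be the fibre coordinate relative to the generator $\gamma^{-1}(dx)^m$ of $L$. The pluricanonical form
$$w\,\gamma^{-1}\Big(dx\wedge\frac{dw}w\Big)^m$$
is globally defined on $Y^\circ$, and its inverse is holomorphic. The associated volume density $|w|^{2/m-2}|\gamma|^{-2/m}$ is locally integrable, including along $w=0$. Thus $Y$ is log terminal.

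Apply §2 to
$$Z=\{(x,y)\in D\times(Y^\circ\cap B):\ \pi(x)=[y]\}.\tag{3.1}$$
Put $g_D(x)=\max\{g(x,y):|y|=1/2\}$ and $P=P_{g_D}$.

A disc $\varphi$ in $D$, holomorphic near $\overline\Delta$, lifts to the cone. After multiplying the lift by an outer function, we may assume that $|y|=1/2$ on $\partial\Delta$. It is then a disc $F$ in $Z$ with $\langle g\circ F\rangle\le\langle g_D\circ\varphi\rangle$.

So if $P(x_j)<c$, Corollary 2.4 applies to suitable points $z_j$ over $x_j$. Project the resulting discs to $D$. Their Fubini–Study areas on $\Delta$ equal $\int_{\partial\Delta}d^c\log|f_j|^2$, and these integrals converge. By $(*)$, the sequence $x_j$ has a limit point in $D$. ∎

## §4. Holomorphic convexity and the proof of the main theorem

The exhaustion $P$ need not be continuous. We therefore prove the version of Takayama's theorem [13] that we need.

**Lemma 4.1.** *Let $D$ be a locally Stein domain over a manifold $X$ of Fano type. If $D$ has a psh exhaustion $P\ge0$, then $D$ is holomorphically convex.*

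**Proof.** We may assume that $D$ is connected and noncompact. Let $n=\dim X$, and let $A$ be an ample line bundle on $X$ with curvature $\omega>0$. The complement in $D$ of the preimage of a hyperplane section is Stein by [3]. Hence Hörmander's $L^2$-estimates with singular weights hold on $D$ (see [22]).

*Step 1.* There are constants $k$ and $C$ with the following property. For every locally bounded psh function $\phi$ on $D$ and every $x\in D$, there is $s\in H^0(D,A^k)$ with
$$|s(x)|^2=e^{\phi(x)},\qquad\int_D|s|^2e^{-\phi}\,\omega^n\le C.\tag{4.1}$$
Indeed, apply the Ohsawa–Takegoshi theorem on the Stein preimage of a coordinate ball about $\pi(x)$. Multiply the result by a cut-off function from $X$, and correct it using a weight with a logarithmic pole of order $n$ over $\pi(x)$. The constants are uniform because $X$ is compact.

Let $W\subset D$ be a noncompact irreducible closed analytic set. We claim that $H^0(D,A^k)|_W$ is infinite-dimensional. Suppose that $s_1,\dots,s_r$ is a basis. Choose $x_j\in W$ with $P(x_j)\nearrow\infty$, and a convex increasing function $\alpha$ such that
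$$e^{-\alpha(P(x_j))}\sum_i|s_i(x_j)|^2\to0 .$$
Put $\phi=\alpha\circ P$. Restriction from the weighted $L^2$-space to the span of the $s_i$ is continuous. So $|s|^2\le C'\sum|s_i|^2$ on $W$ for all sections satisfying the bound in (4.1). This contradicts (4.1) at $x_j$ for large $j$.

*Step 2.* Since $X$ is of Fano type, $K_X^{-1}$ has a singular metric that is locally integrable and has curvature at least $2\varepsilon\omega$ for some $\varepsilon>0$. Regard this metric as a volume form $dV$.

Fix $x\in D$. Let $T$ be the common zero set of all sections of $A^k$ that vanish at $x$ to order at least $nk/\varepsilon$. These sections form a subspace of finite codimension. By Step 1, every irreducible component of $T$ is compact. The function $P$ is constant on each of them. Therefore the connected component $T_0$ of $T$ through $x$ is compact, and $P=P(x)$ on it.

Choose countably many of these sections $s_i$, with common zero set $T$, such that $\sum|s_i|^2$ converges locally uniformly. Put
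$$\psi=\frac\varepsilon k\log\sum|s_i|^2 .$$
Then $dd^c\psi\ge-\varepsilon\omega$, the function $\psi$ is locally bounded off $T$, and $e^{-\psi}$ is not integrable at $x$.

*Step 3.* Let $K\subset\{P<c\}$ be compact, and let $K'$ be the closure of $\{P<c+1\}$. Suppose that $P(x)>\sup_{K'}P$. Then $T_0\cap K'=\varnothing$. Choose a smooth function $\beta$ with compact support in $D\setminus K'$, equal to $1$ near $T_0$ and to $0$ near $T\setminus T_0$.

For $t>0$, solve $\bar\partial v_t=\bar\partial\beta$ with
$$\int_D|v_t|^2e^{-\psi-tP}dV\le\frac1\varepsilon\int_D|\bar\partial\beta|^2e^{-\psi-tP}dV\le C_1e^{-t(c+1)} .$$
The function $f_t=\beta-v_t$ is holomorphic, and $f_t(x)=1$. Its squared $L^2$-norm on $\{P<c\}$ is $O(e^{-t})$, so $|f_t|<1/2$ on $K$ for large $t$. Thus the holomorphic hull of $K$ lies in $\{P\le\sup_{K'}P\}$ and is compact. ∎

**Proof of the main theorem.** *Part 1.* By Lemma 3.1, $D$ satisfies $(*)$. Let $\psi\ge0$ be a smooth strictly psh exhaustion of $X$. By the maximum principle, each $D_c=\{\psi\circ\pi<c\}$ also satisfies $(*)$.

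Theorem 3.2 gives a real-valued, upper semicontinuous, strictly psh exhaustion $P+\psi\circ\pi$ of $D_c$. A complex space with such an exhaustion is Stein [6]. Sublevel sets of a continuous psh function on a Stein space are Runge [21], so $D_c$ is Runge in $D_{c+1}$. As the union of a Runge chain of Stein spaces, $D$ is Stein.

*Part 2.* A holomorphically convex domain is disc-convex by the maximum principle. The converse follows from Lemma 3.1, Theorem 3.2 and Lemma 4.1. A Stein domain contains no rational curve.

Suppose finally that $D$ is holomorphically convex but not Stein. Then it contains a compact analytic set of positive dimension. This set is projective, so it contains a compact curve $C$.

Consider $P_g$ on the domain (3.1). The cone over the normalization of $C$ is a normal surface, so the pull-back of $P_g$ is bounded above near its vertex. We obtain points $z_j\in Z$ with $p(z_j)\to0$ and $P_g(z_j)$ bounded.

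In Corollary 2.4, the limit $f=\lim p\circ F_j$ now has an isolated zero at $0$. Let $\varphi_j$ be the projections of the $F_j$ to $D$, and normalize the area of a line to be $1$. For every $0<r<1$,
$$\lim_{j\to\infty}\operatorname{area}\varphi_j(r\Delta)=\int_{|\zeta|=r}d^c\log|f|^2\ \ge\ \operatorname{ord}_0f\ \ge1 .$$
So the area concentrates at $0$. By disc-convexity, the discs $\varphi_j(\overline\Delta)$ stay in a compact subset of $D$. Gromov compactness gives a nonconstant holomorphic sphere in $D$. ∎

**Proof of Corollary 1.** By [23], every boundary point of $D$ has a neighbourhood $U$ and a continuous function $\varrho$ on $\overline D\cap U$ that is negative and psh in $D\cap U$ and vanishes on $\partial D\cap U$.

Let $\varphi_j$ be as in the definition of disc-convexity. After shrinking the disc slightly, every subsequence has a further subsequence converging in $X$ to a connected stable curve $w\colon C\to\overline D$ with $w(\partial C)\subset D$.

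Away from the nodes, $\varrho\circ w$ is a locally uniform limit of subharmonic functions. By continuity it is subharmonic on each branch through a node as well. The maximum principle shows that $w^{-1}(\partial D)$ is open in $C$. It is also closed and misses $\partial C$, so it is empty. Hence $D$ is disc-convex, and the main theorem applies. ∎

**Proof of Corollary 2.** A compact symplectic submanifold of dimension $2k$ pairs nontrivially with $\pi^*\omega^k$, so $H_{2k}(D,\mathbb R)\ne0$. A Stein manifold of dimension $n$ has no homology in degrees above $n$. Thus $D$ is not Stein, and the main theorem gives a rational curve. ∎
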